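\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\B}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\sW}{\mathsf W}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}

\title[Parabolic restriction of braid group representations]{Parabolic restriction of irreducible\\ braid group representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $B$ be the braid group of a complex reflection group, or an extended affine braid group. We prove that an irreducible complex representation of $B$ restricts semisimply to a parabolic subgroup if, and only if, one specific central element of that subgroup is diagonalisable. In general, the monodromy filtration of this element has semisimple layers. This applies to finite and affine Hecke algebras at all complex parameters. We deduce that the Jacquet modules of any irreducible representation of a reductive $p$--adic group have monodromy filtrations with semisimple layers, as was known for real groups.
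\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Let $V$ be an irreducible representation of a braid group $B$, and $B'\subset B$ a parabolic subgroup. When is the restriction of $V$ to $B'$ semisimple, and what is its structure when it is not? The same question arises for the simple modules of Hecke and Birman--Murakami--Wenzl algebras, and for the Jacquet modules of irreducible representations of $p$--adic groups.

There is an evident obstruction. The full twist $z\in B'$ is central, and must therefore be diagonalisable if $V|_{B'}$ is semisimple. The purpose of this paper is to prove that there is no other obstruction, and that the nilpotent part of $z$ controls the restriction in all cases.

\subsection{}
For symmetric groups, the simple modules all of whose restrictions are semisimple were classified by Kleshchev \cite{Kl}. For affine Hecke algebras of type $A$, they are the calibrated modules, on which the Jucys--Murphy elements are diagonalisable \cite{Ra,Ru}. These results rest on the combinatorics of tableaux.

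For real reductive groups, Casian--Collingwood \cite{CC} studied weight filtrations with semisimple layers on Jacquet modules, and Emerton--Nadler--Vilonen \cite{ENV} identified the Jacquet functor with nearby cycles. For Hecke algebras whose simple modules are built from perverse sheaves, as in \cite{CG}, information of the same kind can be extracted from the decomposition theorem. These methods need a classification of the simple modules, or a geometric model for them. We know of no earlier result which covers arbitrary braid group representations, arbitrary Hecke parameters, or all Bernstein blocks.

\subsection{}\label{ss:A}
All representations are complex. Those of braid groups and Hecke algebras are assumed to be finite--dimensional. If $z$ is an automorphism of a representation $V$, let $N$ be the logarithm of its unipotent part, and $\sW$ the monodromy filtration of $N$ (see \ref{ss:filtration}). We say that $V$ is \emph{$z$--pure} if every layer $\gr^{\sW}_kV$ is semisimple.

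\begin{theorem}
Let $B$ be the braid group of a finite complex reflection group, $B'\subseteq B$ a parabolic braid subgroup, and $z\in B'$ its full twist. If $V$ is a semisimple representation of $B$, then $V|_{B'}$ is $z$--pure.
\end{theorem}

\subsection{}\label{ss:B}
Let now $\B$ be the extended affine braid group of a root datum, with Bernstein generators $T_i$, $i\in I$, and $\theta_x$, $x\in X$. For $J\subseteq I$, let $\B_J$ be the subgroup generated by $\{T_j\}_{j\in J}$ and all the $\theta_x$. Call $\lambda\in X$ \emph{$J$--dominant} if $\langle\lambda,\alpha_i^\vee\rangle$ is zero for $i\in J$, and positive for $i\notin J$.

\begin{theorem}
If $V$ is a semisimple representation of $\B$ and $\lambda$ is $J$--dominant, then $V|_{\B_J}$ is $\theta_\lambda$--pure.
\end{theorem}

\subsection{}\label{ss:C}
Since Theorem \ref{ss:B} places no condition on the eigenvalues of the $T_i$, it can be applied to every Bernstein block of a $p$--adic group. Let $G$ be a connected reductive group over a non--archimedean local field, $P=MU$ a parabolic subgroup, and $A_M$ the maximal split torus in the centre of $M$.

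\begin{theorem}
Let $\pi$ be an irreducible smooth representation of $G$, and let $a\in A_M$ be such that $|\alpha(a)|<1$ for every root $\alpha$ of $A_M$ in $U$. Then, the Jacquet module $\pi_U$ is $a$--pure.
\end{theorem}

\subsection{}
Purity has the following consequences in each of the three settings (Proposition \ref{ss:consequences}).
\begin{itemize}
\item The restriction is semisimple if, and only if, the central element is diagonalisable.
\item If its largest Jordan block has size $m$, the Loewy length of the restriction lies between $m$ and $2m-1$. Both bounds are attained.
\item If no composition factor is repeated, the restriction is semisimple.
\end{itemize}

\subsection{}
Our proof realises parabolic restriction as a nearby cycle functor, by rescaling the directions transverse to a stratum. Its one deep ingredient is Kashiwara's conjecture on semisimple perverse sheaves, now a theorem (see \ref{ss:kashiwara}). The use of such a degeneration goes back to Verdier's specialisation and, for Jacquet functors, to \cite{ENV}. The idea of applying graded nearby cycles to an arbitrary semisimple representation of a configuration space group is taken from Hanany's work on $\operatorname{Aut}(F_n)$ \cite{Ha}; see also \cite[Thm.~9.19]{BBT}.

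Our contribution is the reduction to Kashiwara's conjecture, and we prove nothing new in Hodge theory. The question answered here is a natural one, but we do not know of a place where it is stated as a conjecture. We do not compute the layers, nor do we compare the filtrations attached to different $\lambda$.

\subsection{Outline of the paper}
Section \ref{s:pure} collects the formal properties of pure modules, and Section \ref{s:deg} gives a geometric criterion for purity. Theorems \ref{ss:A}, \ref{ss:B} and \ref{ss:C} are proved in Sections \ref{s:finite}, \ref{s:affine} and \ref{s:jacquet} respectively. Section \ref{s:examples} shows that the bounds are sharp, and that the hypotheses cannot be dropped.

\section{Pure modules}\label{s:pure}

\subsection{The monodromy filtration \cite[1.6.1]{De}}\label{ss:filtration}
Let $N$ be a nilpotent endomorphism of an object $V$ in an abelian category. There is a unique finite increasing filtration $\sW$ of $V$ such that
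\[
N\sW_k\subseteq\sW_{k-2}
\qquad\text{and}\qquad
N^k:\gr^{\sW}_kV\xrightarrow{\ \sim\ }\gr^{\sW}_{-k}V\quad(k\geq0).
\]
By uniqueness, $\sW$ is preserved by exact functors, and is unchanged if $N$ is multiplied by a non--zero scalar. If $N^m=0$, then $\gr^{\sW}_kV=0$ for $|k|\geq m$.

Assume that the category is $\C$--linear and that $\End(V)$ is finite--dimensional. Any automorphism $z$ of $V$ then has a Jordan decomposition $z=z_s\exp(N)$, where $z_s$ and $N$ are polynomials in $z$. The filtration $\sW$ of this $N$ is the one used to define $z$--purity. A module is $z$--pure if, and only if, it is $z^r$--pure for some, or any, integer $r\neq0$.

\subsection{Consequences of purity}\label{ss:consequences}
Let $V\neq0$ be a representation of finite length, and $z$ a central element which acts by a scalar on each composition factor. Let $m$ be the least integer such that $N^m=0$, and $\ell$ the Loewy length of $V$.

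\begin{proposition}
If $V$ is $z$--pure, the following holds.
\begin{enumerate}
\item $m\leq\ell\leq2m-1$. In particular, $V$ is semisimple if, and only if, $z$ is diagonalisable.
\item For any simple module $D$, the polynomial $\sum_k[\gr^{\sW}_kV:D]\,v^k$ is a sum of quantum integers $v^{j}+v^{j-2}+\cdots+v^{-j}$.
\item If the composition factors of $V$ are pairwise non--isomorphic, then $V$ is semisimple.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Since $z$ is diagonalisable on any semisimple subquotient of $V$, $N$ acts by zero on it. Thus, $N$ maps each term of the radical filtration into the next, and $m\leq\ell$. The filtration $\sW$ has at most $2m-1$ non--zero layers, all of them semisimple, so that $\ell\leq2m-1$.

(2) Let $d_k=[\gr_k^{\sW}V:D]$. For $k\geq0$, the isomorphism $N^k$ gives $d_k=d_{-k}$. The map $N:\gr^{\sW}_{k+2}V\to\gr^{\sW}_kV$ is injective, because $N^{k+2}$ is injective on $\gr^{\sW}_{k+2}V$. Hence $d_{k+2}\leq d_k$, and the claim follows.

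(3) By (2), a composition factor of $\gr^{\sW}_kV$ with $k\neq0$ occurs at least twice in $V$. Therefore $V=\gr_0^{\sW}V$.
\end{proof}

\subsection{Change of group}\label{ss:clifford}
We shall use the following standard forms of the theorems of Clifford and Maschke, for finite--dimensional complex modules.
\begin{enumerate}
\item A semisimple representation of a group is semisimple over any normal subgroup.
\item A representation of a group is semisimple if, and only if, it is semisimple over a given subgroup of finite index.
\item If $A$ is a crossed product of an algebra $A^\circ$ by a finite group, an $A$--module is semisimple if, and only if, it is semisimple over $A^\circ$.
\end{enumerate}

\section{Degenerations}\label{s:deg}

\subsection{Kashiwara's conjecture}\label{ss:kashiwara}
The following statement was conjectured by Kashiwara \cite{Ka}. It was proved by Mochizuki \cite{Mo}. A second proof is due to Drinfeld \cite{Dr}, and relies on cases of de Jong's conjecture established by B\"ockle--Khare \cite{BK} and Gaitsgory \cite{Ga}.

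\begin{theorem}
Let $f$ be a regular function on a complex algebraic variety, and $\mathcal F$ a semisimple perverse sheaf with complex coefficients. Let $\sW$ be the monodromy filtration on the perverse sheaf of nearby cycles $\Psi_f\mathcal F$. Then, $\gr^{\sW}\Psi_f\mathcal F$ is semisimple.
\end{theorem}

It is essential for us that $\mathcal F$ is not required to be of geometric origin, or to have quasi--unipotent local monodromy.

\subsection{A criterion for purity}\label{ss:criterion}
Let $\cX$ be a smooth connected algebraic variety, and $f:\cX\to\C$ a smooth morphism such that $\cX_0=f^{-1}(0)$ is non--empty and connected. Set $\cX^*=\cX\setminus\cX_0$. Let $\Delta\subset\C$ be the closed unit disc, $\Delta^*=\Delta\setminus\{0\}$, $K$ a connected manifold, and
\[
j:K\times\Delta\longrightarrow\cX
\]
a continuous map such that $f(j(u,t))=t$. Denote by $j_0:K\to\cX_0$ its restriction to $t=0$.

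A local system $\cL$ on $\cX^*$ gives rise, by pull--back along $j$, to a representation $V$ of $\pi_1(K\times\Delta^*)=\pi_1(K)\times\Z$. Let $z$ be the automorphism of $V$ given by the generator of $\Z$.

\begin{proposition}
Assume that $\cL$ is semisimple, and that the image of $\pi_1(K)$ under $j_0$ is normal in $\pi_1(\cX_0)$. Then, $V$ is a $z$--pure representation of $\pi_1(K)$.
\end{proposition}

\begin{proof}
Since $f$ is a submersion, any point of $\cX_0$ has an analytic neighbourhood $O\times D$, where $O$ is contractible, $D$ is a disc centred at $0$, and $f$ is the second projection. On $O$, the nearby cycle sheaf $\Psi$ of $\cL$ is constant. Its fibre is the space of sections of $\cL$ over the universal cover of $O\times(D\setminus\{0\})$. Thus, $\Psi$ is a local system on $\cX_0$, endowed with the automorphism given by the deck transformation.

Since $f\circ j=t$, the map $j$ lifts to the covers defined by $\log t$. Pulling back sections therefore identifies $j_0^*\Psi$ with the representation $V$ of $\pi_1(K)$, and the deck transformation with $z^{\pm1}$.

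The intermediate extension $\mathcal F$ of $\cL[\dim\cX]$ is a semisimple perverse sheaf on $\cX$. Nearby cycles only depend on the restriction to $\cX^*$, so that $\Psi_f\mathcal F=\Psi[\dim\cX_0]$. By Theorem \ref{ss:kashiwara}, $\gr^{\sW}\Psi$ is semisimple as a perverse sheaf, and therefore as a local system. In other words, $\gr^{\sW}V$ is a semisimple representation of $\pi_1(\cX_0)$. The result now follows from \ref{ss:clifford} (1).
\end{proof}

\section{Braid groups of complex reflection groups}\label{s:finite}

\subsection{Parabolic braid subgroups \cite{BMR}}\label{ss:parabolic}
Let $W\subset GL(\h)$ be a finite complex reflection group, and $\mathcal A$ its set of reflecting hyperplanes. For $H\in\mathcal A$, let $\alpha_H$ be a linear form with kernel $H$. Set $\h^\circ=\h\setminus\bigcup_HH$. The braid group and the pure braid group of $W$ are $B=\pi_1(\h^\circ/W)$ and $P=\pi_1(\h^\circ)$.

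Let $W'\subseteq W$ be a parabolic subgroup, $F=\h^{W'}$, and $E$ the $W'$--stable complement of $F$. Let $\mathcal A'\subseteq\mathcal A$ consist of the hyperplanes containing $F$, and set
\[
F^\circ=F\setminus\bigcup_{H\notin\mathcal A'}H,
\qquad\qquad
E^\circ=E\setminus\bigcup_{H\in\mathcal A'}H.
\]
Fix $x\in F^\circ$, and a $W'$--stable open ball $D\subset E$ centred at $0$, so small that $x+D$ meets no hyperplane outside $\mathcal A'$. Set $K=D\cap E^\circ$. The inclusion $K\subset E^\circ$ is a homotopy equivalence.

The map $u\mapsto x+u$ induces a homomorphism $\pi_1(K/W')\to B$, whose image is the parabolic braid subgroup $B'$. The image $P'$ of $\pi_1(K)$ is contained in $P$, and has finite index in $B'$. The \emph{full twist} $z\in P'$ is the class of the loop $s\mapsto x+e^{2\pi is}u$, $s\in[0,1]$. It is central in $B'$, since it comes from a circle action on $K/W'$.

\subsection{Proof of Theorem \ref{ss:A}}
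Consider the variety
\[
\cX=\{(v,u,t)\in F\times E^\circ\times\C\ :\ \alpha_H(v+tu)\neq0\ \text{ for all }H\notin\mathcal A'\}
\]
and the function $f=t$. Since $\cX$ is open in $F\times E\times\C$, it is smooth and connected, and $f$ is smooth. Moreover, $\cX_0=F^\circ\times E^\circ$ is connected.

If $H\in\mathcal A'$, then $\alpha_H(v+tu)=t\alpha_H(u)$. It follows that
\[
(p,f):\cX^*\longrightarrow\h^\circ\times\C^\times,
\qquad\qquad p(v,u,t)=v+tu,
\]
is an isomorphism. In particular, $p$ is surjective on fundamental groups. By \ref{ss:clifford} (2), $V$ is a semisimple representation of $P$. The corresponding local system on $\h^\circ$ therefore pulls back to a semisimple local system $\cL$ on $\cX^*$.

Define $j:K\times\Delta\to\cX$ by $j(u,t)=(x,u,t)$. This takes values in $\cX$ because $tu\in D$. The map $j_0$ identifies $\pi_1(K)$ with the second factor of $\pi_1(\cX_0)=\pi_1(F^\circ)\times\pi_1(E^\circ)$, which is normal. Since $p(j(u,t))=x+tu$, the group $\pi_1(K)$ acts on $j^*\cL$ through $P'$, and the generator of $\pi_1(\Delta^*)$ acts as the full twist.

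By Proposition \ref{ss:criterion}, $\gr^{\sW}V$ is semisimple over $P'$. The filtration $\sW$ is stable under $B'$ since $z$ is central in $B'$, and $\gr^{\sW}V$ is semisimple over $B'$ by \ref{ss:clifford} (2). \qed

\subsection{Quotient algebras}
Theorem \ref{ss:A} applies to the simple modules of any finite--dimensional quotient of $\C B$. Examples include the Hecke algebra of $W$ and the Birman--Murakami--Wenzl algebras, at arbitrary complex parameters.

\begin{corollary}
Let $A$ be a finite--dimensional semisimple quotient of $\C B$, and $A'\subseteq A$ the image of $\C B'$. Then, $A'$ is semisimple if, and only if, the image of $z$ is a semisimple element of $A$.
\end{corollary}

\begin{proof}
The regular representation of $A$ is semisimple over $B$, and faithful over $A'$. Apply Theorem \ref{ss:A} and Proposition \ref{ss:consequences} (1) to it.
\end{proof}

\subsection{Type $A$}
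Let $B_n$ be Artin's braid group, with generators $\sigma_i$ and Jucys--Murphy elements $L_k=\sigma_{k-1}\cdots\sigma_2\sigma_1^2\sigma_2\cdots\sigma_{k-1}$, $2\leq k\leq n$. The following result removes the Hecke relation from the characterisation of completely splittable modules.

\begin{corollary}
For an irreducible representation $V$ of $B_n$, the following are equivalent.
\begin{enumerate}
\item $L_2,\dots,L_n$ are diagonalisable on $V$.
\item $V$ is semisimple over each of $B_2\subset\cdots\subset B_n$.
\item $V$ is semisimple over every parabolic braid subgroup.
\end{enumerate}
\end{corollary}

\begin{proof}
The $L_k$ commute, and the full twist of $B_k$ is $z_k=L_2\cdots L_k$. Hence (1) holds if, and only if, all the $z_k$ are diagonalisable, and (3)$\Rightarrow$(2)$\Rightarrow$(1) follows from Schur's lemma. The full twist of a parabolic subgroup $B_{k_1}\times\cdots\times B_{k_r}$ is a product of commuting conjugates of $z_{k_1},\dots,z_{k_r}$. It is therefore diagonalisable if (1) holds, and (3) follows from Theorem \ref{ss:A}.
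\end{proof}

\section{Affine braid groups}\label{s:affine}

\subsection{Toric arrangements \cite{vdL}}\label{ss:toric}
Let $(X,R,X^\vee,R^\vee)$ be a reduced root datum, with positive roots $R^+$, simple roots $\{\alpha_i\}_{i\in I}$ and Weyl group $W$. Let $\mathbb T=X\otimes\C^\times$. Elements of $X$ are cocharacters of $\mathbb T$, and coroots are characters of $\mathbb T$. For $J\subseteq I$, let $R_J$ and $W_J$ be the corresponding root subsystem and Weyl group, and set
\[
\mathbb T_J^\circ=\{h\in\mathbb T\ :\ \alpha^\vee(h)\neq1\ \text{ for all }\alpha\in R_J\},
\qquad\qquad\mathbb T^\circ=\mathbb T^\circ_I.
\]
Fix a point $h_0\in X\otimes\R_{>0}$ such that $\alpha^\vee(h_0)<1$ for all $\alpha\in R^+$. The extended affine braid group $\B$ is the orbifold fundamental group of $\mathbb T^\circ/W$ based at $h_0$. It contains $\pi_1(\mathbb T^\circ)$ with index $|W|$, and is generated by the following elements.
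\begin{itemize}
\item For $x\in X$, the class $\theta_x$ of the loop $s\mapsto x(e^{2\pi is})\,h_0$.
\item For $i\in I$, the class $T_i$ of the straight path from $h_0$ to $s_ih_0$ in $X\otimes\R_{>0}$, modified to pass the mirror of $s_i$ along a small half circle in the direction $\alpha_i$.
\end{itemize}
Up to the usual choices of sign, these are the Bernstein generators.

\subsection{The subgroup $\B_J$}\label{ss:levi}
Assume that $J\neq I$, let $\lambda$ be $J$--dominant, and set
\[
K=\{h\in\mathbb T_J^\circ\ :\ |\alpha^\vee(h)|<1\ \text{ for all }\alpha\in R^+\setminus R_J\}\subseteq\mathbb T^\circ.
\]

\begin{lemma}
The inclusion $K\subset\mathbb T_J^\circ$ is a homotopy equivalence. The image of $\pi_1(K)$ in $\B$ is a subgroup of finite index of $\B_J$, and $\theta_\lambda$ is central in $\B_J$.
\end{lemma}

\begin{proof}
The subgroup $\lambda(\C^\times)$ is fixed by $W_J$, and acts on $\mathbb T_J^\circ$ by translations. The continuous function
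\[
r(h)=\max_{\alpha\in R^+\setminus R_J}\frac{\log|\alpha^\vee(h)|}{\langle\lambda,\alpha^\vee\rangle}
\]
satisfies $r(\lambda(e^s)h)=r(h)+s$ for $s\in\R$. Thus, $\mathbb T^\circ_J\cong r^{-1}(0)\times\R$, and $K$ corresponds to $r^{-1}(0)\times\R_{<0}$. This proves the first claim.

Since $W_J$ permutes $R^+\setminus R_J$, it preserves $K$. By the first claim, the orbifold fundamental group of $K/W_J$ is the extended affine braid group of the root datum with roots $R_J$. It is therefore generated by the paths $\theta_x$ and $T_j$, $j\in J$, of \ref{ss:toric}, and these paths lie in $K$. Indeed, $|\alpha^\vee|$ is constant along $\theta_x$. Along the straight path from $h_0$ to $s_jh_0$, $\log|\alpha^\vee|$ is affine, and is negative at both ends if $\alpha\in R^+\setminus R_J$. The image of this group in $\B$ is thus $\B_J$, and it contains the image of $\pi_1(K)$ with finite index.

Finally, $\theta_\lambda$ comes from a circle action on $K$ which commutes with $W_J$, and is therefore central.
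\end{proof}

\subsection{Proof of Theorem \ref{ss:B}}
If $J=I$, then $\theta_\lambda$ is central in $\B$, so that $N=0$ and there is nothing to prove. Assume that $J\neq I$, and consider the variety
\[
\cX=\{(h,t)\in\mathbb T\times\C\ :\ t^{\langle\lambda,\alpha^\vee\rangle}\alpha^\vee(h)\neq1\ \text{ for all }\alpha\in R^+\}
\]
with the function $f=t$. The exponents are non--negative, and vanish precisely for $\alpha\in R_J$. Hence $\cX$ is open in $\mathbb T\times\C$, $f$ is smooth, and $\cX_0=\mathbb T^\circ_J$ is connected. The map
\[
(p,f):\cX^*\longrightarrow\mathbb T^\circ\times\C^\times,
\qquad\qquad p(h,t)=\lambda(t)h,
\]
is an isomorphism. By \ref{ss:clifford} (2), $V$ defines a semisimple local system on $\mathbb T^\circ$, and its pull--back $\cL$ under $p$ is semisimple.

The definition of $K$ shows that $K\times\Delta\subset\cX$. Let $j$ be this inclusion. By Lemma \ref{ss:levi}, $j_0$ is an isomorphism on fundamental groups. Since $p(h,1)=h$, the group $\pi_1(K)$ acts on $j^*\cL$ through its image in $\B_J$. The generator of $\pi_1(\Delta^*)$ acts by the loop $s\mapsto\lambda(e^{2\pi is})h_0$, which is $\theta_\lambda$.

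By Proposition \ref{ss:criterion}, $\gr^{\sW}V$ is semisimple over $\pi_1(K)$. By Lemma \ref{ss:levi} and \ref{ss:clifford} (2), it is a semisimple representation of $\B_J$. \qed

\section{Hecke algebras and Jacquet modules}\label{s:jacquet}

\subsection{Affine Hecke algebras}\label{ss:affine-hecke}
Let $\cH$ be the affine Hecke algebra of the root datum, with arbitrary, possibly unequal, parameters in $\C^\times$. It is a quotient of $\C\B$, and the image of $\C\B_J$ is the parabolic subalgebra $\cH_J$. The following is thus a special case of Theorem \ref{ss:B}.

\begin{corollary}
If $V$ is a semisimple $\cH$--module and $\lambda$ is $J$--dominant, then $V|_{\cH_J}$ is $\theta_\lambda$--pure.
\end{corollary}

\subsection{Graded Hecke algebras}\label{ss:graded}
Let $\HH=\HH(R,k)$ be the graded Hecke algebra with real parameters $k$. It is generated by $W$ and the symmetric algebra $S(\fa_\C)$, where $\fa=X\otimes\R$. Let $\HH_J$ be the subalgebra generated by $W_J$ and $S(\fa_\C)$. An $\HH$--module has \emph{real weights} if all elements of $\fa$ act with real eigenvalues.

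We use Lusztig's second reduction theorem in the following form (\cite[Thm.~9.3]{Lu}, see also \cite{BM}). There is an affine Hecke algebra $\cH$, with positive real parameters, which acts on every $\HH$--module $V$ with real weights. The element $\theta_x$ acts as $\exp(x)$ and, for every $J\subseteq I$, the algebras $\cH_J$ and $\HH_J$ have the same image in $\End(V)$.

\begin{corollary}
If $V$ is a semisimple $\HH$--module with real weights and $\lambda$ is $J$--dominant, then $V|_{\HH_J}$ is $\exp(\lambda)$--pure.
\end{corollary}

\begin{proof}
The case $J=I$ of the reduction theorem shows that $V$ is semisimple over $\cH$. The algebras $\cH_J$ and $\HH_J$ have the same submodules in $V$, so that the result follows from Corollary \ref{ss:affine-hecke}.
\end{proof}

\subsection{Bernstein blocks}\label{ss:solleveld}
Let $G$ be as in \ref{ss:C}, $Q$ a parabolic subgroup with Levi factor $L$, and $\sigma$ an irreducible unitary supercuspidal representation of $L$. Set $\fa=X_*(A_L)\otimes\R$, and let $H:A_L\to X_*(A_L)$ be the valuation map.

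For a Levi subgroup $M\supseteq L$, let $\Rep_\sigma(M)$ be the category of representations of finite length whose irreducible subquotients have cuspidal support $(L,\sigma\otimes\chi)$, with $\chi$ a positive real unramified character. The category of all representations of $M$ of finite length is a direct sum of categories of this form.

We use the following description of these categories, due to Solleveld \cite{So}. There is a reduced root system $R$ in $X_*(A_L)\otimes\mathbb Q$ whose coroots are positive rational multiples of roots of $A_L$ in $G$, and a real parameter function $k$. The group $Q$ determines a positive system in $R$. For every Levi subgroup $M\supseteq L$ which is standard with respect to $Q$, let $R_M\subseteq R$ be the subsystem coming from $M$. Then, the following holds.
\begin{enumerate}
\item There is a crossed product $\HH_M$ of $\HH(R_M,k)$ by a finite group, contained in $\HH_G$, and an equivalence between $\Rep_\sigma(M)$ and the category of $\HH_M$--modules with real weights.
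\item These equivalences take parabolic induction along $MQ$ to induction from $\HH_M$ to $\HH_G$.
\item They take the action of $a\in A_M$ to a scalar multiple of the action of $\exp(cH(a))$, where $c\neq0$ is a real constant fixed by the normalisation.
\end{enumerate}
Property (3) expresses the fact that $S(\fa_\C)$ arises, through the exponential map, from the algebra of functions on the torus of unramified characters of $L$.

By second adjointness, (2) identifies restriction from $\HH_G$ to $\HH_M$ with the $\Rep_\sigma(M)$--component of the normalised Jacquet functor for the parabolic subgroup opposite to $MQ$.

\subsection{Proof of Theorem \ref{ss:C}}
Twisting by a character of $M$ does not affect purity, so we may assume that $\pi_U$ is normalised. It has finite length, and it suffices to treat its component in each category $\Rep_\sigma(M)$. If this component is non--zero, then $\pi\in\Rep_\sigma(G)$.

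Choose $Q$ inside the parabolic subgroup opposite to $P$. Let $V$ be the simple $\HH_G$--module corresponding to $\pi$. By \ref{ss:solleveld}, the component in question corresponds to $V|_{\HH_M}$, and the logarithm of the unipotent part of $a$ corresponds to a non--zero multiple of the nilpotent part of $H(a)$.

The subsystem $R_M$ is standard, say $R_M=R_J$. The element $H(a)$ pairs to zero with the roots of $A_L$ in $M$. By the assumption on $a$, its pairings with the roots of $A_L$ in $U$ are non--zero and of the same sign. Choose the root datum whose lattice is
\[
X=\Z R\oplus\bigl(X_*(A_L)\cap\fa^{W}\bigr).
\]
Since $X$ has full rank in $X_*(A_L)\otimes\mathbb Q$, a non--zero integer multiple $\lambda$ of $H(a)$ lies in $X$ and is $J$--dominant. It defines the same monodromy filtration as $a$.

By \ref{ss:clifford} (3), $V$ is semisimple over $\HH(R,k)$. By Corollary \ref{ss:graded}, $\gr^{\sW}V$ is semisimple over $\HH(R_M,k)$. The filtration is stable under $\HH_M$, because it comes from an endomorphism of $\pi_U$. A second application of \ref{ss:clifford} (3) shows that $\gr^{\sW}V$ is semisimple over $\HH_M$. \qed

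\subsection{Semisimple Jacquet modules}
Combining Theorem \ref{ss:C} with Proposition \ref{ss:consequences} yields the following.

\begin{corollary}
Let $\pi$ be an irreducible smooth representation of $G$, and $a$ as in Theorem \ref{ss:C}. The following are equivalent.
\begin{enumerate}
\item $\pi_U$ is a semisimple representation of $M$.
\item The centre of $M$ acts semisimply on $\pi_U$.
\item The element $a$ acts semisimply on $\pi_U$.
\end{enumerate}
These conditions hold whenever the composition factors of $\pi_U$ are pairwise non--isomorphic.
\end{corollary}

\section{Examples}\label{s:examples}

\subsection{The bounds on the Loewy length}
Let $n\geq3$, and $q$ a primitive $n$th root of unity. The reduced Burau representation of $B_{n+1}$ at $q$ is irreducible, since $1+q+\cdots+q^n\neq0$. Its restriction to $B_n$ is the unreduced Burau representation, which is uniserial with layers of dimensions $1,n-2,1$. The full twist of $B_n$ acts as $q^n=1$ on the reduced Burau submodule, and trivially on the quotient, so that $m\leq2$. Since $\ell=3$, we have $m=2$ and $\ell=2m-1$.

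Consider next the affine Hecke algebra of $GL_2$ with parameter $q\neq1$. The principal series induced from the trivial character of $X$ is simple, and of dimension two. Its restriction to $\C[X]$ is a single Jordan block, so that $\ell=m=2$.

\subsection{Other Artin groups}
Theorem \ref{ss:A} does not extend to all Artin groups. Let $B_3$ act on $\C^2$ by the reduced Burau representation at a primitive cube root of unity. This is a non--split extension of two characters, on which the full twist acts trivially. Extend it to the Artin group $B_3*\Z$ by letting the new generator move the invariant line. The result is irreducible, but its restriction to the parabolic subgroup $B_3$ is not pure.

\subsection{Positive characteristic}
Theorem \ref{ss:A} also fails over $\overline{\mathbb F}_2$. Let $B_3$ act through $S_3$ on the two--dimensional simple module. The full twist $\sigma_1^2$ of $B_2$ acts trivially, whereas $\sigma_1$ acts by a non--trivial Jordan block.

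\end{document}
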